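\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\pa}{\partial}
\newcommand{\ep}{\epsilon}
\newcommand{\vt}{\vartheta}

\begin{document}

\title[Failure of boundary rigidity for H\"older metrics]{Boundary rigidity fails for H\"older continuous metrics in dimensions three and higher}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass{53C65, 53C24, 35R30}

\begin{abstract}
Every simple Riemannian metric in dimension $n\geq 3$ has exactly the same boundary distance function as infinitely many non-isometric H\"older continuous metrics. These can be taken conformal to it, equal to it near the boundary, and arbitrarily close to it in a H\"older norm. Alternatively, their conformal class can be prescribed away from the boundary. In particular, travel times neither determine a H\"older continuous sound speed nor distinguish it from an anisotropic medium.
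\end{abstract}

\maketitle

\section{Introduction}

In this paper we prove an analogue of the Nash--Kuiper theorem \cite{Nash,Kuiper} for the boundary rigidity problem. Recall that a continuous Riemannian metric $g$ on a compact manifold with boundary $M$ defines a distance
$$
d_g(x,x')=\inf_\gamma\int|\dot\gamma|_g\,dt,
$$
the infimum being over Lipschitz curves from $x$ to $x'$. The problem is to recover $g$, up to isometry, from the restriction of $d_g$ to $\pa M\times\pa M$, i.e.\ from first arrival times. Its linearization is the geodesic X-ray transform. Michel \cite{Michel} conjectured that recovery is possible if $g$ is {\em simple}, i.e.\ smooth and non-trapping, with strictly convex boundary and no conjugate points.

For smooth metrics much is known. Euclidean domains are rigid \cite{Gromov}, as are simple surfaces \cite{PU}, and simple metrics are rigid within their conformal class \cite{MR,Croke}. In dimension $\geq3$, Uhlmann and Vasy \cite{UV} inverted the X-ray transform near a convex boundary point. This led to the boundary rigidity theorem of Stefanov, Uhlmann and Vasy \cite{SUV} in the presence of a convex foliation. Vasy \cite{Vasy} then removed layer stripping from the linear argument, while noting that the nonlinear problem still requires localization unless the unknown is a priori close to a known background. Recently, tensor tomography has been settled on all simple manifolds \cite{TT}, and lens rigidity on non-trapping surfaces with strictly convex boundary \cite{Stefanov}; see \cite{Yi} for the status of Michel's conjecture.

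These results are proved for metrics with a well-behaved geodesic flow. The problem itself involves no derivatives of the metric, so one may ask whether rigidity is a property of distances or a consequence of regularity. We show that it fails, for every metric, once H\"older continuous competitors are allowed. Convexity, a known conformal class, a known boundary layer and closeness to the background do not help.

\begin{thm}\label{thm:main}
Let $(M,g)$ be simple, of dimension $n\geq3$, and let $h$ be any smooth metric on $M$ equal to $g$ near $\pa M$. Set $\alpha=10^{-7}(n-1)^{-2}$. There is a positive function $c\in C^{0,\alpha}(M)$, equal to $1$ outside a non-empty open set $\Omega\Subset M^\circ$, such that
$$
d_{c^2h}=d_g\quad\text{on }\pa M\times\pa M.
$$
There is moreover a relatively closed null set $Z\subset\Omega$ such that every continuous metric $g'\geq c^2h$ which equals $c^2h$ on $Z\cup(M\setminus\Omega)$ has these same boundary distances. If $h=g$, then $\|c-1\|_{C^{0,\alpha}}$ can be made arbitrarily small.
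\end{thm}

Thus there are non-constant H\"older sound speeds in a ball whose travel times are exactly Euclidean. Taking only $h$ Euclidean, any simple anisotropic inclusion is exactly imitated by an isotropic one. The medium can also be slowed down at will on $\Omega\setminus Z$, so not even the volume is determined. Applying the theorem in a small ball gives:

\begin{cor}\label{cor:main}
Let $(M,g)$ be any smooth compact Riemannian manifold of dimension $n\geq3$, and $O\subset M^\circ$ a non-empty open set. Arbitrarily close to $g$ in $C^{0,\alpha}$ there is a continuum of metrics $c^2g$, with distinct volumes and with $c=1$ outside $O$, for which the following agree with those of $g$: all distances between points outside $O$, and the least length in each free homotopy class.
\end{cor}

The metrics we construct are not smooth, and Michel's conjecture for smooth metrics is not decided here. We have not tried to optimize $\alpha$.

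That oscillating Riemannian metrics can {\em approximate} a prescribed distance is well known, see e.g.\ \cite{BBF}. The difficulty is to achieve equality with a continuous metric. Our shortest paths run along disjoint fast highways, as in Hedlund's example \cite{Hedlund}. To reproduce distances with error $\Delta^2$ one needs about $\Delta^{-2(n-1)}$ geodesics. If the metric is to vary only slightly, the highways must be much more than $\Delta^2$ apart to prevent shortcuts, and there is just too little room for this.

The key idea is to let geodesics {\em share} highways, in two ways. Near $\pa\Omega$ we replace geodesics by lattice paths, many of which overlap. These paths are related to the consistent digital segments of \cite{CPS}. Further inside, geodesics through a common point share a route, which the triangle inequality makes harmless. As a result, dividing $\Delta$ by $\lambda$ multiplies the number of inner highways by much less than $\lambda^{2(n-1)}$, and one can iterate. Lower bounds for distances come from perturbed distance functions to boundary points, in the spirit of \cite{Ivanov}. The highways are separated by random displacements, as in \cite{GG}.

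In Section~\ref{sec:network} we construct the highways as abstract graphs and calibrate them. In Section~\ref{sec:metric} we embed them, pass to the limit, and prove Theorem~\ref{thm:main} and Corollary~\ref{cor:main}.

\section{The network of digital geodesics}\label{sec:network}

Write $k=n-1$, $\Theta=\pa M$, $d=d_g$ and $d_\theta=d(\theta,\cdot)$, and identify $M$ with a ball in $\RR^n$. Let $\rho=d(\cdot,\Theta)-\rho_0$ and $\Omega=\{\rho>0\}$. Here $\rho_0>0$ is so small that, in $\rho\le\rho_0$, the level sets of $\rho$ are strictly convex and $h=g$. Then $\{\rho\geq r\}$ meets every geodesic in an interval when $0\le r\le\rho_0$.

A {\em ray} is an oriented maximal geodesic. We identify it with its pair of endpoints in $\Theta\times\Theta$ and measure distances between rays there. For $x\in\bar\Omega$, the ray from $\theta$ through $x$ is $(\theta,\theta^*(x,\theta))$. By simplicity $\theta^*(x,\cdot)$ and $\theta\mapsto\nabla d_\theta(x)\in S_xM$ are diffeomorphisms.

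We use two standard facts about the excess $\mathsf e=\sum_{i=0}^2d(x_i,x_{i+1})-d(x_0,x_3)$ of a broken geodesic in $\bar\Omega$. They follow from the smooth dependence of geodesics on their endpoints and from cutting corners. If the $x_i$ lie in order within $t$ of a ray, and consecutive distinct ones are at least $r\gg t$ apart, then
\begin{equation}\label{eq:upper}
\mathsf e\le Ct^2/r.
\end{equation}
If $d(x_0,x_1),d(x_2,x_3)\geq r$, and the rays through $x_0,x_1$ and through $x_2,x_3$ are at least $t$ apart, then
\begin{equation}\label{eq:lower}
\mathsf e\geq r^2t^2/C.
\end{equation}

The construction has levels $j=0,1,\ldots$. Put
$$
\kappa=10^{-5}k^{-2},\qquad \Delta_j=\Delta_0^{(1+\ep)^j},\qquad\lambda_j=\Delta_{j-1}/\Delta_j,\qquad r_j=10^{-j-2}\rho_0,
$$
using the same formulae for negative $j$ when needed. When working at level $j$ we write $\Delta=\Delta_j$, $\lambda=\lambda_j$ and
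$$
\phi=\Delta^{6k\kappa},\qquad N=\phi^{-7},\qquad\delta=\phi\Delta,\qquad\sigma=N\Delta,\qquad\omega=N^4\Delta.
$$
Note that $N^{20k}\le\Delta^{-1/100}$. We suppress the rounding of $\Delta,\omega,N$ to powers of $2$.

Constants $C$ depend only on $M,g,h,\rho_0$. The notation $A\lesssim B$ means $A\le\Delta^{-C_n\ep}B$, with $C_n$ depending only on $n$. This absorbs the change of any parameter between adjacent levels. We fix $\ep$ so that all the exponents $C_n\ep$ below are less than $\kappa/100$, and then take $\Delta_0$ small. Thus constants, and powers of $1/r_j$ and $|\log\Delta|$, are smaller than any fixed positive power of $\lambda$.

\subsection*{Boxes and stages}
Divide $\Theta$ into $2n$ faces smoothly parametrized by the unit cube. The dyadic cubes in $\Theta\times\Theta$ of side $\omega$ are the {\em boxes} of level $j$. From each pair $Q\times Q'$, $Q'\times Q$ of distinct boxes of level $0$, select one. A box of level $j$ is {\em active} if it lies in a selected box and its central ray reaches $\rho\geq3r_j$. Children of active boxes are active. Let $\mathcal R_j$ be the set of centers of the dyadic cubes of side $\Delta$ in active boxes of level $j$. If $\gamma\in\mathcal R_j$ lies in the cube of some $\bar\gamma\in\mathcal R_{j-1}$, we call $\bar\gamma$ its parent.

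Let $B$ be an active box whose central ray starts at $\theta_0$. Near that ray use the coordinates $t=d_{\theta_0}$ and $y=\pa_\theta d_\theta|_{\theta_0}-\xi_0$, with $\xi_0$ chosen so that the ray is $y=0$. With $\vt=\theta-\theta_0$,
\begin{equation}\label{eq:taylor}
d_\theta=t+(\xi_0+y)\cdot\vt-\tfrac12\mathsf B(t)\vt\cdot\vt+O(|\vt|^3+|y||\vt|^2),
\end{equation}
with a smooth remainder. Differentiating the eikonal equation twice shows that $\dot{\mathsf B}$ is the Gram matrix of the $\nabla y_i$, so it is uniformly positive definite. By \cite{MW},
$$
\dot{\mathsf B}=\sum_i a_i(t)\,e_i\otimes e_i,
$$
with a fixed finite set of vectors $e_i\in\ZZ^k$ and smooth $a_i\in[1/C,C]$.

Choose $t_B^-$, resp.\ $t_B^+$, uniformly at random in the time interval during which the central ray crosses $r_j\le\rho\le2r_j$ inwards, resp.\ outwards. For $\gamma\in\mathcal R_j\cap B$ choose {\em terminals} $p_\gamma\in\{t=t_B^-\}$ and $q_\gamma\in\{t=t_B^+\}$ uniformly in the discs of radius $\Delta$ about $\gamma$. All random choices are made independently.

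If the parent box $\bar B$ is active, we shall join $p_\gamma$ to $p_{\bar\gamma}$ and $q_{\bar\gamma}$ to $q_\gamma$. In this case $B$ has two {\em stages}, the intervals $[t_B^-+\phi,t_{\bar B}^--\phi]$ and $[t_{\bar B}^++\phi,t_B^+-\phi]$. Otherwise we shall join $p_\gamma$ to $q_\gamma$, and $B$ has the single stage $[t_B^-+\phi,t_B^+-\phi]$. Stages have length at least $r_j$. Level $j$ lives in $\rho\geq r_j/2$, and also in $\rho\le40r_j$ if $j\geq1$, so only adjacent levels meet.

Fix a stage $I=[t_0,t_1]$. Let
$$
\psi(s)=\tfrac12\{s\}(1-\{s\})-\tfrac1{12},\qquad\psi'(s)=\tfrac12-\{s\},
$$
where $\{s\}$ is the fractional part. Then $s^2/2+\psi(s)$ is convex and piecewise linear, and
\begin{equation}\label{eq:bernoulli}
\sum_{m=0}^{N-1}\psi(s+m/N)=\psi(Ns)/N,\qquad\sum_{m=0}^{N-1}\psi'(s+m/N)=\psi'(Ns).
\end{equation}
For each $i$, cut $I$ into $N$ steps over which $a_i$ has equal integrals. Let $\alpha_i(t)$ be constant on each step and run through the numbers $m/N$ in bit-reversed order. Put $\sigma_i=N\delta/\int_Ia_i$ and $s_i=e_i\cdot\vt/\sigma_i+\alpha_i(t)$, and define
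\begin{align*}
H_\chi(t,\vt)&=\sum_ia_i\big(\tfrac12(e_i\cdot\vt)^2+\chi\sigma_i^2\psi(s_i)\big),\qquad0\le\chi\le1,\\
U(t,\vt)&=\int_{t_0}^t\sum_ia_i\sigma_i^2\big(\psi(s_i)-N^{-2}\psi(Ns_i)\big)\,dt'.
\end{align*}
Each $H_\chi$ is convex in $\vt$, and $N\delta/C\le\sigma_i\lesssim\phi\sigma$. By \eqref{eq:bernoulli}, $U$ vanishes at both ends of $I$; we extend it by zero.

An initial string of steps splits into $O(\log N)$ blocks, on each of which $\alpha_i$ runs through a coset of a finite subgroup of $\RR/\ZZ$. Applying \eqref{eq:bernoulli} to each block gives
\begin{equation}\label{eq:discrepancy}
\Big|\int_{t_0}^ta_i\sigma_i\psi'(s_i)\,dt'\Big|+|\pa_\vt U|\le C\delta\log N.
\end{equation}
Each summand of $U$ is periodic with mean zero, so $|U|\le\sigma\Delta$.

Let $\chi_B$ be a cutoff on $B$ which vanishes within $\phi\omega$ of $\pa B$, equals $1$ beyond distance $2\phi\omega$, and has gradient $O(1/\phi\omega)$. Summing over all stages of all levels, set
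\begin{gather*}
u_I(x,\theta)=-\chi_B(\theta,\theta^*(x,\theta))\,U(t(x),\theta-\theta_0),\\
u(x,\theta)=\sum_I\big(u_I(x,\theta)-u_I(x,\theta^*(x,\theta))\big),\qquad W_\theta=d_\theta+u(\cdot,\theta).
\end{gather*}
The function $\theta^*(\cdot,\theta)$ is constant along $\nabla d_\theta$. Hence in the region of level $j$, for unit vectors $v$,
\begin{equation}\label{eq:u}
|u|\le\sigma^2,\qquad|\pa_\theta u|\le\Delta,\qquad|vu|\le C\big(\phi\sigma^2+\Delta\,\angle(v,\nabla d_\theta)\big).
\end{equation}
The same bounds hold for each $u_I$. The function $u$ is odd under $\theta\mapsto\theta^*$, and $d_\theta(x)+d_{\theta'}(x)-d(\theta,\theta')\geq|\theta-\theta^*(x,\theta')|^2/C$. Together with the second bound in \eqref{eq:u}, this gives
\begin{equation}\label{eq:dual}
W_{\theta'}(x)=\max_\theta\big(d(\theta,\theta')-W_\theta(x)\big)+O(\Delta^2).
\end{equation}
So an upper bound for $W_\theta(x')-W_\theta(x)$, valid for all $\theta$, also bounds its absolute value, up to $O(\Delta^2)$.

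\subsection*{Routes}
Consider two terminals to be joined, for $\gamma\in\mathcal R_j$, across a stage $I$. Let the ray through them start at $\theta_1=\theta_0+\vt_1$, have graph $y_1(t)$, and give $\chi_B$ the value $\chi_1$. Its distance from $\gamma$ is $\lesssim\Delta$, and $\dot y_1=\dot{\mathsf B}\vt_1+O(\omega^2)$. On $I$ put
$$
z(t)=\int_{t_0}^t\big(\pa_\vt H_{\chi_1}(t',\vt_1)-\dot y_1(t')\big)\,dt',
$$
and extend $z$ by constants. By \eqref{eq:discrepancy}, $|z|\le C\delta\log N$.

Give the stage a uniformly random translate of the lattice $\delta\ZZ^k$, and let $y_1(t_0)+\zeta$ be its point nearest to $y_1(t_0)$. The {\em route} is the curve
\begin{equation}\label{eq:route}
y(t)=y_1(t)+b(t)(\zeta+z(t)).
\end{equation}
Here $b=1$ on $I$, and $b$ falls linearly to $0$ at the terminals, along two {\em end segments} of length about $\phi$.

Call the route {\em regular} if $\chi_1=1$. On $I$ a regular route satisfies
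\begin{equation}\label{eq:digital}
\dot y=\sum_ia_i\sigma_i\big(\lfloor s_i\rfloor+\tfrac12-\alpha_i\big)e_i.
\end{equation}
Over a complete step, the $i$th term contributes an element of $\delta\ZZ^k$ plus a vector independent of the route.

Colour $\mathcal R_j$ with $C\phi^{-4k}$ colours so that rays of one colour are at least $\Delta\phi^{-2}$ apart. Cut each route into edges, namely its two end segments and $N$ pieces of equal duration. Among regular routes of one stage and one colour, identify coinciding vertices and edges over $I$. Also join routes at common terminals. We make no other identifications. The result is a locally finite directed graph $T$ with a map $X:T\to\Omega$. Give its edges the length element
$$
dL=\sup_\theta\frac{d}{dt}W_\theta(X(t))\,dt.
$$

\begin{lemma}\label{lemma:length}
At level $j$ the following hold.
\begin{enumerate}
\item The $g$-speed of $X$ with respect to $L$ is $1+O(\sigma^2)$.
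\item On an end segment with terminal $p$, for each $\theta$ either $u(p,\theta)=0$, or $dW_\theta/dL\le1-\sigma^2/C$ throughout the segment.
\item A route from $p$ to $q$ has length at most $d(p,q)+C\Delta^2$.
\item A directed path across one stage, between terminals $p$ and $q$, has length at least $d(p,q)$. If its end segments belong to different routes, its length is at least $d(p,q)+\Delta^2/(C\phi^2)$.
\end{enumerate}
\end{lemma}

\begin{proof}
A route makes an angle at most $C\phi^{1/2}\sigma$ with $\nabla d_{\theta_1}$. By \eqref{eq:u}, the derivative of $W_{\theta_1}$ with respect to $g$-arclength is $1+O(\phi\sigma^2)$. That of $W_\theta$ is at most $1-\sigma^2/C$ when $|\theta-\theta_1|\geq\sigma$, and the same is true of $d_\theta+u_I(\cdot,\theta)$. Thus only the window $|\theta-\theta_1|\le\sigma$ matters in the supremum.

In that window $u=u_I$ along the route. Indeed $(\theta,\theta^*)$ is within $C\sigma$ of $\gamma$, and $\sigma\ll\phi\omega$, so any box that contributes contains $\gamma$. It is therefore $B$, its parent or a child. Their other stages are separated from the route by a time $\gtrsim\phi\gg\omega$. This proves (1) and (2), and shows that $L$ is $g$-arclength on end segments.

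On $I$, for $\theta$ in the window, \eqref{eq:taylor} gives
$$
\frac{d}{dt}W_\theta=1+\dot y\cdot\vt-H_{\chi_1}(t,\vt)+O\Big(\omega^3+\frac{\sigma^3}{\phi\omega}+\frac{\sigma^2}{N^2}\Big).
$$
The second error comes from the variation of $\chi_B$, and all three are $O(\Delta^2)$. Since $\dot y$ is a subgradient of the convex function $H_{\chi_1}$ at $\vt_1$, the main term is maximal at $\vt_1$. The end segments make an angle $O(\Delta\log N)$ with $\nabla d_{\theta_1}$. Hence the length of the route exceeds $W_{\theta_1}(q)-W_{\theta_1}(p)=d(p,q)$ by at most $C\Delta^2+C\phi(\Delta\log N)^2$. This is (3).

For (4), let $x_1,x_2$ be the points of the path at times $t_0,t_1$. Between them every $d_\theta+u_I(\cdot,\theta)$ has $L$-derivative at most $1$, and $u_I=0$ at both points. So the length of the path is at least $d(p,x_1)+d(x_1,x_2)+d(x_2,q)$. If the two routes differ, they have the same colour, and \eqref{eq:lower} applies with $r\sim\phi$ and $t\sim\Delta\phi^{-2}$.
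\end{proof}

The purpose of the lattice paths is the factor $\phi$ in the next lemma.

\begin{lemma}\label{lemma:sparse}
The random data can be chosen so that, for every $j$, each ball of radius $R=\Delta^{9/5}$ meets $\lesssim\phi(R/\Delta^2)^k$ edges of level $j$.
\end{lemma}

\begin{proof}
We first bound the expected number of edges meeting a fixed ball, with center $x$.

Consider the edges of regular routes over a stage. At most $C\omega^{-k}$ boxes come near $x$, each with $O(1)$ relevant time pieces. A piece meets $O(1)$ steps. On it, the integers $\lfloor s_i\rfloor$ in \eqref{eq:digital} take at most $C(\omega/N\delta)^k$ sets of values. For each set of values, the possible edges are the $\delta\ZZ^k$-translates of one curve, whose position is uniformly random. The expected number is thus at most
$$
C\omega^{-k}\phi^{-4k}(\omega/N\delta)^k(R/\delta)^k=C\phi^k(R/\Delta^2)^k.
$$

Next, given the times $t_B^\pm$, any single route meets the ball with probability $\lesssim(R/\Delta)^k$. To see this, evaluate \eqref{eq:route} at time $t(x)$. There $y_1$ has density at most $C\Delta^{-k}$, as one sees by varying the nearer terminal. It must lie within $CR+Cb\delta\log N$ of $y(x)$. Given the terminals, $\zeta$ is uniform in a cube of side $\delta$, which supplies the further factor $\min(1,C(R/b\delta)^k)$.

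Only $\lesssim\Delta^{-k}$ rays of $\mathcal R_j$ pass close enough to $x$ to matter. They lie along the graph of the diffeomorphism $\theta^*(x,\cdot)$. Hence $\lesssim\phi\Delta^{-k}$ of them are within $3\phi\omega$ of the boundary of their box, and only these can have irregular routes. An end segment can meet the ball only if one of the random times is within $C\phi$ of $t(x)$, which has probability at most $C\phi/r_j$. This gives the bound in expectation.

The contributions of different boxes of level $\max(j-1,0)$ are independent, and each is at most $N^{9k}$. For a sum $\Sigma$ of independent variables with values in $[0,m]$, Chernoff's inequality gives
\begin{equation}\label{eq:chernoff}
\mathbb P(\Sigma\geq6\,\mathbb E\Sigma+m\tau)\le2^{-\tau}.
\end{equation}
Take $\tau=\Delta^{-1/5}$, and sum over a net of balls and over $j$.
\end{proof}

We fix such a choice from now on.

\subsection*{Labels}
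We now build finite graphs $G_j$ which reproduce distances between the terminals of level $j$.

Divide $\mathcal R_{j-1}$ into $C\lambda^{k/5}$ classes, each $\lambda^{1/10}\Delta_{j-1}$-separated. For each $\bar\gamma\in\mathcal R_{j-1}$, take a disc orthogonal to $\bar\gamma$ halfway between its terminals. In it, number at most $C\lambda^k$ points so that each child $\gamma$ passes within $\Delta$ of one of them, $o_\gamma$. The {\em label} of $\gamma$ consists of the class of $\bar\gamma$ and the number of $o_\gamma$. Rays without a parent receive one extra label. The set $A_j$ of labels satisfies
\begin{equation}\label{eq:labels}
|A_j|\le C\lambda^{6k/5}.
\end{equation}

Let $G_{-1}=\emptyset$. For each label, take a copy of $G_{j-1}$ and attach to its terminals the subgraph of $T$ formed by the level $j$ routes with that label. The disjoint union of these graphs is $G_j$. Thus $G_j\supset G_{j-1}\times A_j$, and $G_j$ maps locally injectively to $T$. Let $\ell_j$ denote the least length of a directed path in $G_j$ between two points.

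\begin{prop}\label{prop:exact}
After changing the lengths of end segments by amounts $\lesssim\Delta^2$, we have for all $\gamma,\gamma'\in\mathcal R_j$
\begin{equation}\label{eq:exact}
\ell_j(p_\gamma,q_{\gamma'})\geq d(p_\gamma,q_{\gamma'}),\qquad
\ell_j(p_\gamma,q_\gamma)\le d(p_\gamma,q_\gamma)+C\Delta_j^2/r_j.
\end{equation}
\end{prop}

\begin{proof}
For rays without a parent this is Lemma~\ref{lemma:length}. For the others we use induction, and put $\eta=\Delta_{j-1}^2/r_j$. The edge leaving $p_\gamma$ and the edge entering $q_\gamma$ each belong to one route only. Rescale their lengths so that, in the copy with the label of $\gamma$,
\begin{align*}
\ell_j(p_\gamma,p_{\bar\gamma})&=d(p_\gamma,o_\gamma)-d(p_{\bar\gamma},o_\gamma),\\
\ell_j(q_{\bar\gamma},q_\gamma)&=d(o_\gamma,q_\gamma)+d(p_{\bar\gamma},o_\gamma)-\ell_{j-1}(p_{\bar\gamma},q_{\bar\gamma}).
\end{align*}
By \eqref{eq:upper}, Lemma~\ref{lemma:length} and the inductive hypothesis, the changes are $O(\eta)$. There is now a path from $p_\gamma$ to $q_\gamma$ of length $d(p_\gamma,o_\gamma)+d(o_\gamma,q_\gamma)$. By \eqref{eq:upper} this gives the upper bound, with $C$ independent of $j$.

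Consider any directed path from $p_\gamma$ to $q_{\gamma'}$. Then $\gamma$ and $\gamma'$ have the same label, and there are three cases.

If the path does not enter $G_{j-1}$ at $p_{\bar\gamma}$, or does not leave it at $q_{\bar\gamma'}$, then Lemma~\ref{lemma:length}(4) gives an excess $\Delta^2/(C\phi^2)\gg\eta$.

If it does both but $\bar\gamma\neq\bar\gamma'$, then these two rays lie in one class. Applying \eqref{eq:lower} to $p_\gamma,p_{\bar\gamma},q_{\bar\gamma'},q_{\gamma'}$ gives an excess $r_j^2\lambda^{1/5}\Delta_{j-1}^2/C\gg\eta$.

Finally, if $\bar\gamma=\bar\gamma'$, then $o_\gamma=o_{\gamma'}$. The length is then at least $d(p_\gamma,o_\gamma)+d(o_\gamma,q_{\gamma'})\geq d(p_\gamma,q_{\gamma'})$.
\end{proof}

We next reduce all degrees to at most $3$. Put $z_*=\Delta^{11/10}$. At each vertex of $T$, number the incoming edges, of which there are at most $N^{9k}$. For $i\geq2$, glue the $i$th edge to the first along a length $iz_*$ starting from the vertex. Treat the outgoing edges likewise. Subdivide into edges with lengths in $[z_*,2z_*]$, and make $X$ affine on each, placing each vertex at the position of one of its preimages.

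The velocities at an old vertex differ by $\lesssim\omega$, so points move by less than $\Delta^{2.05}$. Consequently adjacent velocities differ, and $g$-speeds differ from $1$, by at most $\Delta^{0.9}$. Rebuild the $G_j$ from the images of the routes. Their directed paths lift to the old graphs with the same lengths, so \eqref{eq:exact} persists. So does Lemma~\ref{lemma:sparse}.

We regard $W$ as a map into $\ell^\infty(\Theta)$.

\begin{prop}\label{prop:potential}
There are maps $P_j:G_j\to\ell^\infty(\Theta)$, $1$-Lipschitz along all paths, such that
\begin{equation}\label{eq:P}
\begin{aligned}
\|P_j-W\circ X\|&\lesssim\Delta_i^2&&\text{on edges of level }i,\\
\|P_j-P_{j-1}\|&\lesssim\Delta_j^2&&\text{on }G_{j-1}\times A_j.
\end{aligned}
\end{equation}
\end{prop}

\begin{proof}
We also arrange that $\|P_j-W\circ X\|\le\eta_j$ at the terminals of level $j$, where $\eta_j=\Delta_j^{2-C_n\ep}$ for a fixed large $C_n$. Let $f$ equal $P_{j-1}$ on the copies of $G_{j-1}$, and $W\circ X$ on the rest of $G_j$. By the definition of $L$, \eqref{eq:dual} and induction, the increment of $f$ along a directed path of length $L$ has norm at most $L+C\eta_{j-1}$.

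A general simple path is a union of directed pieces, separated by reversals of direction. At a reversal between two complete edges of level $i$, delete a length $z_*/3$ on either side. The values of $f$ at the two cuts differ by $o(z_*)$. This saves at least $\Delta_i^{11/10}/2\gg\eta_{j-1}$, which pays for the errors of the adjacent pieces. At most two reversals involve incomplete edges. So the bound $L+C\eta_{j-1}$ holds for all paths. By coordinatewise inf-convolution, $f$ is within $C\eta_{j-1}$ of a $1$-Lipschitz map $f_1$.

For paths between terminals of level $j$ the bound improves to $L+\eta_j$. This is clear if there is a reversal. For a directed path, fix $\theta$. If $u(\cdot,\theta)$ vanishes at both terminals, then \eqref{eq:exact} bounds the increment of $W_\theta$ from above. If not, Lemma~\ref{lemma:length}(2) saves $\phi\sigma^2/C\gg\eta_{j-1}$ on an end segment. The bound for the absolute value follows from \eqref{eq:dual}.

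Thus, on these terminals, $f$ is within $\eta_j$ of a map $f_0$ that is $1$-Lipschitz for the graph distance. Let $P_j$ be the coordinatewise median of $f_1$ and the least and greatest $1$-Lipschitz extensions of $f_0$. Then $P_j=f_0$ at the terminals and $\|P_j-f\|\le C\eta_{j-1}$. Summing over levels gives \eqref{eq:P}.
\end{proof}

\section{Construction of the metric}\label{sec:metric}

A {\em track} is a map into $M$, affine on edges, from a locally finite directed metric graph of degree at most $3$, such that adjacent edges have nearly equal velocities. Edges are adjacent if they share a vertex. A {\em normal move} of size $R$ displaces each vertex within the disc of radius $R$ orthogonal to one of its edges, and is interpolated affinely. We always take $R$ much smaller than the edge lengths. The assumption $n\geq3$ enters through the next lemma.

\begin{lemma}\label{lemma:separate}
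Suppose each edge of a track is within $CR$ of at most $m\geq2$ others. Then after a suitable normal move of size $R$, non-adjacent edges are at least $R/(Cm)^{C_n}$ apart. Here $R$ and $m$ may vary, provided that on nearby edges $R$ varies by a factor at most $m$, and $\log m$ by a factor at most $2$.
\end{lemma}

\begin{proof}
Move the vertices independently and uniformly. Let $e,e'$ be non-adjacent, and fix the position of $e'$. Describe the moved line of $e$ by its intersections $\zeta_0,\zeta_1$ with the normal hyperplanes at the original ends of $e$. For constant $R$ their joint density is at most $CR^{-2k}$.

For fixed $\zeta_1-\zeta_0$, the line comes within $w$ of $e'$ only if $\zeta_0$ is within $Cw$ of a certain line in $\RR^k$. The probability of this is at most $C(w/R)^{k-1}\le Cw/R$. Variable radii cost a power of $m$. Each such event is independent of all but a power of $Cm$ of the others. The Lov\'asz local lemma \cite{AS} applies, and compactness handles infinite graphs.
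\end{proof}

We first embed $T$, with orthogonality referring to $g$.

\begin{prop}\label{prop:embed}
After subdividing $T$, moving $X$ by $\lesssim\Delta^{9/5}$ and changing the $P_j$, Proposition~\ref{prop:potential} remains true and the following hold at each level.
\begin{enumerate}
\item Edge lengths lie in $[l_*,2l_*]$, where $l_*=\Delta^{2-6\kappa}$.
\item Adjacent velocities differ, and $g$-speeds differ from $1$, by $\lesssim\Delta^{4\kappa}$.
\item Non-adjacent edges are $\gtrsim\Delta^{2-2\kappa}$ apart.
\end{enumerate}
\end{prop}

\begin{proof}
Make a uniformly random normal move of size $R=\Delta^{9/5}$. By Lemma~\ref{lemma:sparse}, the expected number of edges meeting a ball of radius $l_*$ is
$$
\lesssim\phi(R/\Delta^2)^k(l_*/R)^k=1.
$$
The edges split into boundedly many independent families. By \eqref{eq:chernoff} we can make the actual number $\lesssim1$ for all such balls. Subdivide to length $l_*$, and apply Lemma~\ref{lemma:separate} with $R=\Delta^{2-2\kappa}$. This gives (1)--(3).

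We adjust $P_j$ after each of the two moves $X\to X'$. The velocities change, and the speeds differ from $1$, by at most $s$. For the first move $s$ is $\Delta^{7/10}$, and for the second $\Delta^{4\kappa}$, up to factors $\Delta^{-C_n\ep}$. In both cases $R\sqrt s\lesssim\Delta^2$ and $|\nabla u|\le s$.

Let $a$ be the angle between $\nabla d_\theta$ and the line of an edge. If $a\geq C\sqrt s$, then $|dW_\theta(X')/dL|\le1-s$. If $a\le C\sqrt s$, then $|W_\theta(X')-W_\theta(X)|\lesssim R\sqrt s$, because the move is normal. Choose a function $\mu\lesssim\Delta^2$ on $T$, of slope at most $s$, which exceeds the sum of this last bound and the first bound in \eqref{eq:P}.

Replace each coordinate of $P_j$ by its median with $W_\theta(X')\pm\mu$. Where this changes the value we must have $a\geq C\sqrt s$, so the result is still $1$-Lipschitz. The operation does not increase $\|P_j-P_{j-1}\|$.
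\end{proof}

At each trivalent vertex of $T$ there is a trunk on one side and two branches on the other, with velocities $v_1,v_2$. Slit the trunk along half its length, so that the branching occurs at its midpoint. Call the new graph $T'$, and form $G_j'\to G_j$ from the lifted routes. The point of slitting is that {\em the two branches at a vertex of $G_j'$ initially carry the same values of $P_j$}.

Define $Y:T'\to\Omega$ as follows. Let $\mathbf n$ be the unit vector along the component of $v_1$ orthogonal to $v_2$, with both velocities taken to point away from the vertex. Shift the first half of the first branch by $w_*\mathbf n$, where $w_*=\Delta^{2-3\kappa/2}$. Let the shift fall linearly to zero along the rest of that branch and along its copy of the half trunk. Elsewhere put $Y=X$. Subdividing these branches at their midpoints makes $Y$ a track, and it still satisfies Proposition~\ref{prop:embed}(2).

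For $a$ on the first and $a'$ on the second of the old branches, $\langle X(a)-X(a'),\mathbf n\rangle\geq0$. By Proposition~\ref{prop:embed}(3), this quantity is $\gtrsim\Delta^{2-2\kappa}$ when $a$ is on the far half of its branch. Therefore, with $g$ frozen at the vertex,
\begin{equation}\label{eq:branches}
|Y(a)-Y(a')|_g\geq\max\big(|X(a)-X(a')|_g,\ w_*\big).
\end{equation}

We now separate the copies that make up $G_j'$. From here on orthogonality refers to $h$. Put
$$
w_j=\Delta_j^{2-\kappa},\qquad s_j=\Delta_j^\kappa,\qquad l_j=w_j\lambda_j^\kappa/s_j.
$$
Given $Y_{j-1}$ on $G'_{j-1}$, define $\tilde Y_j$ on $G_j'$ to be $Y_{j-1}$ on each copy of $G_{j-1}'$ and $Y$ on the edges of level $j$. On each attaching edge we correct $Y$ affinely so that the two pieces match.

\begin{prop}\label{prop:copies}
There are tracks $Y_j$ on subdivisions of $G_j'$, with edge lengths in $[l_j,2l_j]$, such that:
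\begin{enumerate}
\item Adjacent velocities differ by at most $s_j$, and adjacent $h$-speeds by at most $s_j^{3/2}$. The same bounds compare $Y_j$ with $Y$ at the terminals of level $j$.
\item Non-adjacent edges are at least $w_j$ apart.
\item The difference $Y_j-\tilde Y_j$ has size $O(w_{j-1}\lambda_j^{-1/20})$ and derivative $O(s_{j-1})$. Its component along the velocity of $\tilde Y_j$ is $O(s_{j-1}^{3/2}l_{j-1})$.
\end{enumerate}
\end{prop}

\begin{proof}
Write $w,s,l$ for the parameters of index $j-1$, and $w',s',l'$ for those of index $j$. Then $s'=s\lambda^{-\kappa}$ and $l'\le l\lambda^{-2+3\kappa}$. Subdivide the edges of level $j$ to length $l$.

By induction and Proposition~\ref{prop:embed}, $\tilde Y_j$ satisfies the adjacency bounds in (1) with $2s$ and $2s^{3/2}$. Each of its edges is within $w/2$ of at most $C|A_j|$ others, all with velocities within $Cs$ of its own. The displacements below are $o(w)$, so no other edges can interfere with it.

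First we round the corners. At each vertex $p$ choose one incident velocity $v_p$. Let $\varphi$ be supported in $[0,l\lambda^{-1/10}]$, with $\varphi(t)=t$ near $0$, $|\varphi'|\le1$ and $|\varphi''|\le C\lambda^{1/10}/l$. On an edge $[0,L]$ from $p$ to $q$, with velocity $v$, add
$$
\varphi(t)(v_p-v)-\varphi(L-t)(v_q-v).
$$
All edges at $p$ now have velocity $v_p$ there.

Next add a uniformly random normal move of size $R=w\lambda^{-1/10}$, and replace each curve by an inscribed polygon with edge lengths in $[l',2l']$. Adjacent velocities now differ by at most
$$
Cs\lambda^{1/10}l'/l+CR/l=o(s').
$$
Adjacent speeds differ by at most $Cs^{3/2}\lambda^{1/10}l'/l+Cs^2=o(s'^{3/2})$. The variation of $h$ along an edge is $O(l)$, which is negligible.

Fix a segment of length $Cl'$ whose direction is within $Cs$ of that of the nearby edges. A given old edge passes within $Csl'$ of it with probability at most $C(sl'/R)^k\le C\lambda^{-3k/2}$. By \eqref{eq:labels}, the expected number of such edges is at most $1$. Apply \eqref{eq:chernoff} over a net of segments. We can then choose the move so that each new edge is within $sl'$ of at most $C|\log\Delta|$ others.

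Finally apply Lemma~\ref{lemma:separate} with size $s'l'\lambda^{-\kappa/2}=w'\lambda^{\kappa/2}$. This gives (2), and changes velocities by $o(s')$ and speeds by $O(s'^2)$. Near the terminals of level $j$ there are no corners to round, so (1) follows. Each of the four displacements satisfies the bounds in (3).
\end{proof}

Let $G_\infty=\bigcup_j\big(G_j'\times\prod_{i>j}A_i\big)$, an increasing union. On $G_\infty$ the maps $Y_j$, their velocities and the $P_j$ converge, to limits $Y_\infty$, $V$ and $P$. Put $\nu=1/|V|_h$. Every directed path in $G_j$ lifts to $G_\infty$, and its length equals the integral of $\nu$ against $h$-arclength along the image under $Y_\infty$.

We also adjoin the points $x\in M\setminus\Omega$ to $G_\infty$, setting $Y_\infty(x)=x$, $P(x)=(d_\theta(x))_\theta$ and $\nu(x)=1$.

\begin{prop}\label{prop:limit}
Let $\beta=\kappa/12$. There is a constant $K$ such that for all $a,a'\in G_\infty$, with $\tau=d_h(Y_\infty(a),Y_\infty(a'))$,
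\begin{equation}\label{eq:whitney}
|\nu(a)-\nu(a')|\le K\tau^\beta,\qquad\|P(a)-P(a')\|\le\nu(a)\tau+K\tau^{1+\beta}.
\end{equation}
If $h=g$, then $K\to0$ as $\Delta_0\to0$.
\end{prop}

\begin{proof}
Suppose first that, for some $i$, both points project to $G_i'$ and their images are less than $w_i/2$ apart. By Proposition~\ref{prop:copies}, their projections lie on equal or adjacent edges. Let $t,t'$ be their signed distances from a common vertex, and let $v$ be a velocity there. Thanks to the slitting, $\|P_i(a)-P_i(a')\|\le|t-t'|$. Parts (1) and (3) of that proposition give
$$
\langle Y_\infty(a)-Y_\infty(a'),v\rangle_h=|v|_h^2(t-t')+O(s_i^{3/2}l_i),
$$
and $V(a),V(a')=v+O(s_i)$. If this situation occurs for all large $i$, then $P$ and $\nu$ agree at $a$ and $a'$. Otherwise take $i$ maximal, so that $\tau\geq w_{i+1}/C$. Using \eqref{eq:P}, and writing $\Delta=\Delta_i$, we obtain
\begin{equation}\label{eq:relative}
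|\nu(a)-\nu(a')|\le\Delta^{\kappa/3},\qquad\|P(a)-P(a')\|\le(\nu(a)+\Delta^{\kappa/3})\tau,\qquad\tau\geq\Delta^2.
\end{equation}
This implies \eqref{eq:whitney} with $K=\Delta_0^{\kappa/6}$.

In the remaining cases we may assume that $h=g$ wherever it is used. Indeed, if $h\neq g$, then pairs with $\tau$ bounded below, including all remaining pairs that involve level $0$, are absorbed into $K$. The case of two points outside $\Omega$ is then trivial.

Otherwise let $j$ be the smaller of the levels involved, and put $\Delta=\Delta_j$. At both points $|\nu-1|\lesssim\Delta^\kappa$, and $P$ is within $\Delta^{3/2}$ of $(d_\theta\circ Y_\infty)_\theta$. This gives \eqref{eq:relative} if $\tau\geq\Delta$. If $\tau<\Delta$, the levels are equal or adjacent, and $\tau\gtrsim w_j$. By \eqref{eq:u} and \eqref{eq:P},
$$
\|P(a)-P(a')\|-(1+\sigma)\,d(X(a),X(a'))\lesssim\Delta^2.
$$
It therefore suffices to show that $d(X(a),X(a'))-\tau\lesssim\Delta^{\kappa/2}\tau$. We distinguish three cases according to the projections of $a,a'$ to $T$.

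If they lie on non-adjacent edges, then $\tau\gtrsim\Delta^{2-2\kappa}$, while $|Y_\infty-X|\lesssim\Delta^{2-3\kappa/2}$.

If they lie on the two branches at a vertex, use \eqref{eq:branches} and $|Y_\infty-Y|\lesssim\Delta^{2-\kappa}$.

If they lie on one edge or on consecutive edges, then $X(a)-X(a')$ is parallel to those edges up to an angle $\lesssim\Delta^{4\kappa}$. The component of $Y_\infty-X$ in that direction is $\lesssim\Delta^{2-\kappa/2}$, while $\tau\gtrsim\Delta^{2-\kappa}$.

In each case \eqref{eq:relative} follows.
\end{proof}

Thus $P$ and $\nu$ descend to the closure $E$ of $Y_\infty(G_\infty)$. It remains to remove the error term in \eqref{eq:whitney}, which we do by slowing the medium down off $E$.

\begin{lemma}\label{lemma:extend}
Let $D$ be the distance of a continuous metric $\bar g$ on $M$, let $E$ be compact, and let $0<\beta\le1$. Suppose that $f:E\to\RR$ satisfies
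$$
|f(x)-f(x')|\le D(x,x')+KD(x,x')^{1+\beta}.
$$
Then $f$ is $1$-Lipschitz for the metric $(1+AD(\cdot,E)^{\beta/4})^2\bar g$. Here $A$ depends only on $K$, $\beta$ and an upper bound for the diameter, and $A\to0$ as $K\to0$.
\end{lemma}

\begin{proof}
Take a curve with ends in $E$, parametrized by $\bar g$-arclength on $[0,L]$. We may assume that $L$ is at most the oscillation of $f$. Let $r(t)$ be the distance from the curve to $E$, and let $F(t)$ be the value of $f$ at a nearest point. For $J=[t,t']$,
\begin{equation}\label{eq:piece}
|F(t)-F(t')|\le|J|+CK|J|^{1+\beta}+C(1+K)(r(t)+r(t')).
\end{equation}
Let $m_J$ be the minimum of $r$ on the middle third of $J$, so that $|J|m_J^{\beta/4}\le3\int_Jr^{\beta/4}$.

Fix $l>0$. Starting from $[0,L]$, split $J$ at a point realizing $m_J$ whenever $|J|>l$ and $m_J\le K|J|^{1+\beta}$. For a split interval the quantity $m_J$ is at most
$$
CK^{1-\beta/4}|J|^{\beta/2}\int_Jr^{\beta/4}.
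$$
The same expression bounds $K|J|^{1+\beta}$ for an unsplit interval longer than $l$.

Lengths of nested intervals decrease by a factor $2/3$ at each step. Summing \eqref{eq:piece} over the final partition therefore gives
$$
|F(L)-F(0)|\le L+CKl^\beta L+C(1+K)K^{1-\beta/4}\int_0^Lr^{\beta/4}.
$$
Now let $l\to0$.
\end{proof}

Extend $\nu$ from $E$ to a positive function on $M$ with the same H\"older bound, and put $\bar g=\nu^2h$. By \eqref{eq:whitney}, Lemma~\ref{lemma:extend} applies to every coordinate of $P$, with a common constant. Define
$$
c=\nu\,\big(1+AD(\cdot,E)^{\beta/4}\big),\qquad Z=E\cap\Omega.
$$
Since $\beta/4=\kappa/48>\alpha$, we have $c\in C^{0,\alpha}$. Also $c=1$ outside $\Omega$, and if $h=g$ then $\|c-1\|_{C^{0,\alpha}}\to0$ as $\Delta_0\to0$.

The set $Z$ is null. Indeed, for large $j$, any compact part of it lies within $Cw_j\lambda_{j+1}^{-1/20}$ of $Y_j(G_j')$, whose total length is at most $Cw_j^{-k}$ by Proposition~\ref{prop:copies}(2).

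Let $g'\geq c^2h$ be continuous, with equality on $E$, and let $\theta,\theta'\in\pa M$. The $\theta$-coordinate of $P$ is $1$-Lipschitz for $g'$ and equals $d_\theta$ on $\pa M$. Hence $d_{g'}(\theta,\theta')\geq d(\theta,\theta')$.

The reverse inequality is immediate if the ray $(\theta,\theta')$ misses $\Omega$. Otherwise, after reversing it if necessary, the ray lies in an active box of every large level. It is then a limit of rays $\gamma_j\in\mathcal R_j$. By \eqref{eq:exact}, $E$ contains curves of $g'$-length $d(p_{\gamma_j},q_{\gamma_j})+o(1)$ whose ends converge to the points where the ray enters and leaves $\Omega$. Adding the two outer pieces of the ray gives $d_{g'}(\theta,\theta')\le d(\theta,\theta')$. {\em This proves Theorem~\ref{thm:main}.}

For the corollary, apply the theorem with $h=g$ to a small geodesic ball in $O$, which is simple, and extend $c$ by $1$. Adding to $c$ small multiples of a non-negative bump function supported in $\Omega\setminus Z$ gives a continuum of volumes, with the same distances between boundary points of the ball. A curve of finite length has only finitely many arcs in the ball that reach $\Omega$. Each such arc can be exchanged for a shortest arc in the ball for the other metric, with the same ends. This does not change the homotopy class or increase the length. {\em This proves Corollary~\ref{cor:main}.}

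\end{document}
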